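\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\fotwo{\ensuremath{\mathsf{FO}^2(\mathord<,\mathord+1,\mathord\sim)}\xspace}
\newcommand\hack{\textsf{HAck}\xspace}
\newcommand\dad{\textup{DTA}$^\#$\xspace}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\J{\mathsf J}
\newcommand\A{\mathsf A}
\newcommand\cone{\operatorname{cone}}
\newcommand\supp{\operatorname{supp}}
\newcommand\tr[2]{\langle #1,#2\rangle}
\newcommand\mv{\Rightarrow}
\newcommand\lp[1]{\textbf{loop}\,\{#1\}}
\newcommand\Call{\textsc{Call}\xspace}
\newcommand\Round{\mathrm{Round}}
\newcommand\ab{\mathfrak a}

\title{\fotwo on data trees, branching counter programs\\
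and hyper-Ackermann completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of \fotwo on finite data trees, that is, of
two-variable first-order logic with child, next sibling, their transitive
closures and data equality. Its satisfiability problem is complete for the
hyper-Ackermannian class $\hack=\mathbf F_{\omega^\omega}$. So are reachability
in extended branching vector addition systems (EBVASS) and emptiness of the data
tree automata \dad, which Jacquemard, Segoufin and Dimino proved equivalent to
it. The logic is therefore strictly harder on trees than on words, and strictly
harder than Petri net reachability. The lower bound uses branching programs in
which some variables are copied rather than divided. The upper bound comes from a
quantitative approximation of reachability sets by linear sets.
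\end{abstract}

\section*{Introduction}

Data trees are finite ordered trees whose nodes hold both a letter and a value
from an infinite set. They abstract XML documents. The two-variable logic \fotwo,
which compares values for equality only, is a basic formalism for reasoning about
them: it expresses keys, inclusion constraints and a fragment of
XPath~\cite{BMSS09}.

On data words its satisfiability problem is equivalent to reachability in vector
addition systems with states (VASS)~\cite{BDMSS11}, and hence
Ackermann-complete~\cite{LS19,CO21,Ler21}. On data trees it is at least as hard as
reachability in branching VASS (BVASS)~\cite{BMSS09}. Jacquemard, Segoufin and
Dimino~\cite{JSD16} found the counter model that matches the logic exactly. In
their extended BVASS (EBVASS), units coming from two sibling subtrees can be
merged in pairs. They asked whether the resulting problems are decidable, and what
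merging adds. We know of no published upper bound for these problems, and of no
published lower bound beyond the one inherited from words.

We prove that these problems are complete for the class \hack of
hyper-Ackermannian problems. In particular no multiply recursive reduction maps
\fotwo on data trees to Petri net reachability.

The lower bound comes first (Sections~\ref{sec-lower} and~\ref{sec-logic}). The
Ackermannian lower bounds for VASS simulate zero tests, provided that their number
does not exceed a budget. Read from the root to the leaves, merging can
\emph{copy} a budget to two subtrees. It then suffices to limit the number of zero
tests along each branch, and not in the whole run. We use this to evaluate exactly
a nested recursion on ordinals below $\omega^\omega$.

The upper bound (Section~\ref{sec-upper}) is a bound on the size of a smallest
run. We show that the reachable configurations in any linear set can be covered by
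linear sets of bounded size, in each of which they are asymptotically dense. The
proof does not assume the decidability of any reachability problem.

\medskip\noindent{\bf Related work.}
Bizi\`ere, Leroux and Sutre~\cite{BLS26} recently proved BVASS reachability
decidable. Their theorem does not cover merging and gives no complexity bound.
Guttenberg, Keskin and Meyer~\cite{GKM25} gave a hyper-Ackermannian algorithm for
pushdown VASS.

Our lower bound builds on the multiplication triples and the cumulative
verification of zero tests of~\cite{CLLLM21}, as developed
in~\cite{CO21,Ler21,Las22}. Copying of counters appears in the alternating BVASS
of~\cite{LS15}, and the encoding of ordinary counters by data values is
from~\cite{BMSS09}.

In the upper bound, our dense and tame sets are variants of the asymptotic
overapproximations of Guttenberg, Czerwi\'nski and Lasota~\cite{GCL25}, which
continue Leroux's geometric approach~\cite{Ler11}. Our monotone systems are a
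branching version of their monotone extended VASS. As in~\cite{BLS26}, we view a
branch as a path whose actions include the reachable configurations hanging off
it. Lemma~\ref{lem-approx} is close in spirit to the wide tree theorem
of~\cite{GKM25}, and the coverability arguments descend from~\cite{KM69,Rac78}.

\section{Preliminaries}

\paragraph{Data trees and logic.}
A data tree is a finite unranked ordered tree with a letter and a data value at
each node. Formulas of \fotwo use two variables, a unary predicate for each
letter, the child, next sibling, descendant and following sibling relations, and
the relation $x\sim y$ of having equal data values.

\paragraph{Counter automata.}
An EBVASS with $D$ counters builds configurations $(q,v)$, with $v\in\N^D$, from
the leaves of a tree upwards. Leaves carry $(q_0,0)$. An $\epsilon$-transition
changes the state and adds $1$ or $-1$ to a counter. An up-transition combines two
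configurations, using a finite set of constraints
$\mathsf C_i\ominus\mathsf C_j\to\mathsf C_l$. One use of such a constraint takes
a unit from counter $i$ of one child and a unit from counter $j$ of the other, and
gives a unit to counter $l$ of the parent. Constraints may be used any number of
times, as long as no counter of a child becomes negative. What remains in the
children is added to the parent. Reachability asks whether a given $(q,0)$ can be
built. (Input letters can be stored in the states, so we omit them.)

We do not need the definition of the automata \dad, only the following result.
Its reductions are explicit, primitive recursive constructions.

\begin{theorem}[\cite{JSD16}]\label{thm-jsd}
Satisfiability of \fotwo on data trees, emptiness of \dad and reachability in
EBVASS are inter-reducible.
\end{theorem}

\paragraph{Fast-growing functions.}
The letters $\varphi,\psi$ denote strictly increasing functions on $\N$ that
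exceed the identity, and $\sigma$ is the successor function. Define operators
$\J_k$ on such functions by
\[
\J_0\varphi(n)=\varphi^{n+1}(n),\qquad
\J_{k+1}\varphi(n)=(\J_k^{\,n+1}\varphi)(n).
\]
Induction on $k$ shows that $\varphi\le\J_k\varphi$, that $\J_k$ preserves
inequalities between functions on any interval $[s,\infty)$, and that
\begin{equation}\label{eq-J}
\J_k^{\,m}\varphi\le\J_{k+1}\varphi\quad\text{on }[m,\infty).
\end{equation}
In the fast-growing hierarchy, $F_{\omega^k}=\J_k\sigma$ and
$F_{\omega^\omega}(n)=\J_{n+1}\sigma(n)$.

The class \hack consists of the problems decidable in time
$F_{\omega^\omega}(p(n))$ for a multiply recursive $p$. It is closed under
multiply recursive reductions, which are the ones used for hardness, and under
elementary overheads in running time. No \hack-hard problem is decidable in
multiply recursive time, whereas every Ackermannian problem is.
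See~\cite{Sch16}.

\begin{theorem}\label{thm-main}
The three problems of Theorem~\ref{thm-jsd} are \hack-complete.
\end{theorem}

Every problem in \hack reduces to distinguishing, for a two-counter Minsky machine
$\mathcal M$ and a number $n$, the case where $\mathcal M$ accepts within
$F_{\omega^\omega}(n)$ steps from the case where it does not accept at all. (Let
$\mathcal M$ simulate a Turing machine that decides the problem.) Hardness thus
follows from Theorems~\ref{thm-lower} and~\ref{thm-logic} below, and membership
from Theorem~\ref{thm-upper}.

\section{From Minsky machines to branching programs}\label{sec-lower}

\subsection{Definition of branching programs}

A \emph{branching program} has finitely many variables ranging over $\N$, all
initially $0$. They are of two kinds, \emph{counters} and \emph{budgets}. The
instructions are increments, decrements (which block on $0$), nondeterministic
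jumps, \textbf{branch} and \textbf{halt}. A \textbf{branch} continues at two given
locations. The value of each counter is divided arbitrarily between the two
continuations, while the value of each budget is copied to both. A run is thus a
finite tree, read from the root downwards. It is \emph{accepting} if every leaf is
a \textbf{halt} at which all counters are $0$. There are no zero tests.

\begin{theorem}\label{thm-lower}
From a Minsky machine $\mathcal M$ and $n\ge1$ in unary one can construct in
polynomial time a branching program with the following properties. If $\mathcal M$
accepts within $F_{\omega^\omega}(n)$ steps, the program has an accepting run. If
the program has an accepting run, $\mathcal M$ accepts.
\end{theorem}

The program guesses the value of a fast-growing function and verifies it
recursively. The budgets hold the index of the function, and also limit the zero
tests available on the current branch.

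\subsection{The functions to be evaluated}

For strictly increasing $f$ on the positive integers with $f(m)>m$, put
\[
\A_0f=f\circ f,\qquad \A_{j+1}f(m)=(\A_j^{2m}f)(1).
\]

\begin{lemma}\label{lem-growth}
$\A_jf$ is strictly increasing, $\A_jf(m)\ge f(m+1)$, and $\A_{j+1}f\ge\J_jf$ on
the positive integers.
\end{lemma}
\begin{proof}
The first two claims are clear for $j=0$. If they hold for $j$, then
$(\A_j^{a+b}f)(1)\ge(\A_j^af)(b+1)$. Taking $(a,b)=(2m,2)$ and $(0,2m)$ gives them
for $j+1$. Taking $(a,b)=(m+1,m-1)$ gives $\A_{j+1}f(m)\ge(\A_j^{m+1}f)(m)$, from
which the third claim follows by induction on $j$.
\end{proof}

Let $k=n+2$, and let $e_0,\dots,e_k$ be the unit vectors of $\N^{k+1}$. For
$\beta\in\N^{k+1}$ put $H_\beta=\A_0^{\beta_0}\cdots\A_k^{\beta_k}\sigma$. Then
$H_0=\sigma$, and if $j$ is least with $\beta_j>0$,
\begin{equation}\label{eq-H}
H_\beta(m)=\begin{cases}
H_{\beta-e_0}(H_{\beta-e_0}(m))&\text{if }j=0,\\
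H_{\beta-e_j+2me_{j-1}}(1)&\text{if }j>0.
\end{cases}
\end{equation}
Lemma~\ref{lem-growth} gives $H_{e_k}(n)\ge F_{\omega^\omega}(n)$. We represent a
number $m$ by any triple $\tr mC=(m,C,4mC)$.

\subsection{Reduction from Minsky machines to branching programs}

The budgets are $b_0,\dots,b_k$. The counters are four triples $x,y,u,v$ of
\emph{data counters}, the \emph{pools} $c_0,\dots,c_{k+1}$, the \emph{debts}
$d_0,\dots,d_k$, and a primed copy of each of these. For $0\le j\le k$, let $X_j$
consist of the data counters, $c_0,\dots,c_j$, $d_0,\dots,d_{j-1}$ and their
primed copies. The \emph{mass} $\mu_j$ is the sum of the counters in $X_j$. A
valuation is \emph{balanced} if
\begin{equation}\label{eq-bal}
d_j=2b_j\mu_j
\end{equation}
for all $0\le j\le k$.

We write $z\mv w$ for decrementing $z$ and incrementing $w$. A \textbf{loop}
repeats its body any number of times.

\paragraph{Rounds.}
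For a partial map $\pi$ on the unprimed counters of $X_j$, the macro
$\Round_j(\pi)$ is
\begin{quote}
for each $z\in\operatorname{dom}\pi$: \lp{$z\mv z'$; $d_j\mv c_{j+1}$};\\
for each $z\in\operatorname{dom}\pi$: \lp{$z'\mv\pi(z)$; $d_j\mv c_{j+1}$}.
\end{quote}
It preserves $\mu_j$, and each line decreases $d_j$ by at most $\mu_j$. Call the
round \emph{exact} if it decreases $d_j$ by $2\mu_j$. This happens if and only if
all counters of $X_j\setminus\operatorname{dom}\pi$ are initially zero and every
loop empties its source. An exact round thus performs zero tests, moves the
contents of the counters according to $\pi$, and leaves the primed counters of
$X_j$ at zero.

\paragraph{The recursive procedure.}
The procedure \Call decrements and increments $y_1$. It then chooses an
\emph{index} in $\{0,\dots,k,\infty\}$ and executes the corresponding code below.
Recursive calls come last, so they are plain jumps. Maps between triples are
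componentwise.

\begin{description}
\item[Index $0$.]
Decrement $b_0$;\\
for $t=1,2,3$: \lp{$c_0\mv u_t$; $c_0\mv v_t$};\\
\textbf{branch} into\\
\hspace*{1em}$\Round_0(x\mapsto x,\ u\mapsto y,\ c_0\mapsto c_0)$; \Call\\
\hspace*{1em}$\Round_0(v\mapsto x,\ y\mapsto y,\ c_0\mapsto c_0)$; \Call.

\item[Index $j$, for $1\le j\le k$.]
Decrement $b_j$;\\
\lp{$x_1\mv c_j$; increment $b_{j-1}$ twice};\\
for $t=1,2,3$: \lp{$y_t\mv u_t$; $x_2\mv c_j$};\\
$x_2\mv v_1$; \lp{$x_2\mv v_2$; four times $x_2\mv v_3$};\\
$\Round_j(v\mapsto x,\ u\mapsto y,\ x_2\mapsto c_{j-1},\ x_3\mapsto d_{j-1},\
c_0,\dots,c_j\mapsto c_j)$; \Call.

\item[Index $\infty$.]
Decrement $y_1$; \lp{decrement $x_1$ and $y_1$};\\
\lp{decrement $x_2$ and $y_2$; decrement $y_3$ four times};\\
\lp{decrement $x_3$ and $y_3$};\\
for each pool: \lp{decrement it}; \textbf{halt}.
\end{description}

\paragraph{Correctness.}
The calls of a run form a tree. The valuation of a call is the one at its start.

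\begin{lemma}\label{lem-exact}
Let $p$ be a balanced call of index $i$ in an accepting run. Then $i$ is the least
$j$ with $b_j>0$, or $\infty$ if there is none. The rounds of $p$ are exact, and
its children satisfy~\eqref{eq-bal} for all $j\ge i$.
\end{lemma}
\begin{proof}
The \emph{$j$-region} is the least set of calls that contains $p$ and the children
of each of its members of index at most $j$. Its members of index greater than $j$
are its \emph{exits}. We prove for $j=k,\dots,0$ that $d_j=0$ at the exits, that
all members satisfy~\eqref{eq-bal} for $j$, and that the members of index $j$ have
exact rounds.

An exit of index $\infty$ halts without touching $d_j$, so $d_j=0$. An exit of
finite index $l>j$ belongs to the $l$-region, so its round is exact. The counter
$d_j$ lies in $X_l$ outside the domain of that round, and the call does not touch
it before the round. Again $d_j=0$.

A call of index less than $j$ keeps $b_j$ and distributes $d_j$ and $\mu_j$ among
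its children. A call of index $j$ decrements $b_j$ and distributes $\mu_j$. The
round leading to a child of mass $\mu$ then decreases $d_j$ by at most $2\mu$.
Induction from the exits upwards gives $d_j\le2b_j\mu_j$ throughout the region. It
also shows that equality at a member of index at most $j$ forces equality at its
children, and exactness of its rounds if its index is $j$. Equality holds at $p$,
which proves the claim for $j$.

Finally, if $j<i$ then $p$ is itself an exit, so $b_j\mu_j=0$. As
$\mu_j\ge y_1\ge1$, we get $b_j=0$. If $i$ is finite, the call decrements $b_i$, so
$b_i>0$.
\end{proof}

A valuation has \emph{parameters} $(\beta,m,C)$, where $m\ge1$, if it is balanced,
its budgets are $\beta$, $x=\tr mC$, and $u$, $v$ and the primed counters are
zero.

\begin{lemma}\label{lem-call}\leavevmode
\begin{enumerate}
\item[(a)] If a call with parameters $(\beta,m,C)$ occurs in an accepting run, then
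$y=\tr{H_\beta(m)}{C'}$ for some $C'$.
\item[(b)] For all $\beta,m,C'$ there are $C$ and $B$, with $B=0$ if $\beta_0=0$,
such that \Call has an accepting run from every valuation with parameters
$(\beta,m,C)$, $y=\tr{H_\beta(m)}{C'}$ and $c_0\ge B$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use lexicographic induction on $(\beta_k,\dots,\beta_0)$. In part~(a),
Lemma~\ref{lem-exact} determines the index and makes the rounds exact.

\smallskip\noindent{\bf Case 1:} $\beta=0$. The debts are zero. The code of index
$\infty$ can empty all counters exactly when
$y=(x_1+1,\,x_2,\,x_3+4x_2)=\tr{m+1}C$. This proves both parts, with $C=C'$.

\smallskip\noindent{\bf Case 2:} $\beta_0>0$. The loops make $u=v$. Exactness forces
$x$ and $u$ to go entirely to the first child, and $v$ and $y$ entirely to the
second. Both children are balanced, with budgets $\beta-e_0$. By induction the
first child gives $u=\tr{m'}{C_2}$ for some $C_2$, where $m'=H_{\beta-e_0}(m)$. The
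second child therefore has parameters $(\beta-e_0,m',C_2)$, and~(a) follows
from~\eqref{eq-H}.

For~(b), obtain $(C_2,B_2)$ from $(\beta-e_0,m',C')$, and then $(C,B_1)$ from
$(\beta-e_0,m,C_2)$. Let $B$ be $B_1+B_2$ plus twice the sum of the entries of
$\tr{m'}{C_2}$. Put this triple in $u$ and $v$, and divide the pools so that the
children get at least $B_1$ and $B_2$ in $c_0$. For fixed budgets $\beta$, the
equations~\eqref{eq-bal} express the debts as linear functions of the other
counters. We can thus divide the debts so that both halves satisfy these equations
with budgets $\beta$. After exact rounds both children are balanced, and the
induction hypothesis applies.

\smallskip\noindent{\bf Case 3:} the least $j$ with $\beta_j>0$ is positive.
Exactness forces the loops to empty $x_1$ and $y$. The child then has the original
$y$, an input $x=\tr1{C''}$, $b_{j-1}=2m$ and $d_{j-1}=4mC$. Every unit of its $x$
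and $y$ was matched by a decrement of $x_2$, and the rest of $x_2$ went to
$c_{j-1}$. Hence its mass $\mu_{j-1}$ is $C$, and it satisfies~\eqref{eq-bal} for
$j-1$. Its budgets and debts below $j-1$ are zero. So it has parameters
$(\beta-e_j+2me_{j-1},1,C'')$, and~(a) follows from~\eqref{eq-H}.

For~(b), obtain $(C'',B'')$ for the child. Let $C$ be $B''$ plus the sum of the
entries of $y$ and of $\tr1{C''}$. Since $d_0,\dots,d_{j-1}$ are zero, the call can
be executed with an exact round. The child receives $c_{j-1}=B''$. This suffices,
because $B''=0$ unless $j=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lower}]
The program sets $b_k=1$. It puts $\tr nC$ in $x$ for a guessed $C$, and puts one
arbitrary triple both in $y$ and in three new counters $z_1,z_2,z_3$. Each
increment of a data counter comes with two increments of $d_k$. The program then
simulates $\mathcal M$ as described below, and jumps to \Call. This call has
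parameters $(e_k,n,C)$. By Lemma~\ref{lem-call} it can accept, for some $C$,
exactly when the guessed triple is of the form $\tr N{C'}$ with $N=H_{e_k}(n)$.

The counters $g_1,g_2$ of $\mathcal M$ are new counters of the program. They are
incremented by $z_2\mv g_i$ and decremented by $g_i\mv z_2$. A zero test of $g_i$
decrements $z_1$ and executes two rounds on $\{g_1,g_2,z_2\}$, with new primed
copies. In these rounds $\pi$ is the identity on $\{g_{3-i},z_2\}$, and each loop
iteration decrements $z_3$ in place of a debt. Once $\mathcal M$ accepts, loops
move $g_1$ and $g_2$ to $z_2$, any number of further zero tests are made, and a
loop empties $z_2$.

The new counters are never touched again, so in an accepting run they are all zero
at this point. There were at most $2N$ rounds. Each decreased $z_3$ by at most
$2C'$, and together they decreased it by $4NC'$. Hence all were exact, all zero
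tests were correct, and $\mathcal M$ accepts. Conversely, a computation with at
most $N$ steps can be simulated with $C'=N$.
\end{proof}

\section{From branching programs to \fotwo}\label{sec-logic}

\begin{theorem}\label{thm-logic}
From a branching program one can construct in polynomial time a sentence of \fotwo
that is satisfiable if and only if the program has an accepting run.
\end{theorem}
\begin{proof}
A letter consists of a program location and a mark, \emph{first} or \emph{second}.
The sentence says that the tree follows the control flow. The root has the initial
location, a \textbf{halt} has no child, a \textbf{branch} has a first and a second
child, any other node has just a first child, and all children have appropriate
locations. Two variables suffice for this. To bound the number of children, we
require that a node with a next sibling be marked first and that its next sibling
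be marked second.

For each counter $z$ the sentence also says:
\begin{enumerate}
\item[(1)] distinct increments of $z$ have distinct data values, and so do distinct
decrements of $z$;
\item[(2)] each decrement of $z$ has an increment of $z$ with the same value among
its ancestors, and each increment has a decrement with the same value among its
descendants.
\end{enumerate}
For each budget $b$ it says:
\begin{enumerate}
\item[(3)] each decrement of $b$ has an increment of $b$ with the same value among
its ancestors;
\item[(4)] no decrement of $b$ has a decrement of $b$ with the same value among its
proper descendants.
\end{enumerate}

\noindent{\bf From runs to models.}
Let each increment create a token with a fresh data value, and let each decrement
consume an available token and take its value. A \textbf{branch} divides the tokens
of a counter and copies those of a budget. In an accepting run every token of a
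counter is consumed exactly once, and every token of a budget at most once per
branch. This gives (1)--(4).

\smallskip\noindent{\bf From models to runs.}
Conditions (1) and (2) pair the increments of $z$ with its decrements. Define the
value of $z$ on entering a node as the number of pairs whose increment is strictly
above the node and whose decrement is in its subtree. These values respect all
instructions and vanish at the root and at the leaves. By (3) and (4), every path
from the root has at least as many increments of $b$ as decrements. So no budget
becomes negative.
\end{proof}

\begin{remark}\label{rem-fixed}
A branching program, read from the leaves upwards, is also an EBVASS with one
counter per variable. For each budget $b$, allow arbitrary increments at the leaves
and add the constraint $\mathsf C_b\ominus\mathsf C_b\to\mathsf C_b$. This permits
copying, and never gives a child a larger budget than its parent. Our programs have
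$O(k)$ variables and reach $N\ge F_{\omega^{k-1}}(n)$. Taking $k=2$ shows that
EBVASS reachability is Ackermann-hard for a fixed number of counters. For VASS it
is primitive recursive in every fixed dimension~\cite{LS19}.
\end{remark}

\section{From EBVASS to bounded runs}\label{sec-upper}

\begin{theorem}\label{thm-upper}
If $(q,0)$ is reachable in an EBVASS of size $n$ with $D\ge1$ counters, then it is
reachable with at most $F_{\omega^{O(D)}}(O(n))$ transitions.
\end{theorem}

No counter value exceeds the number of transitions, so exhaustive search then
decides reachability within \hack. As we only need to bound a size, the case
distinctions below need not be effective.

We first introduce \emph{tame} sets, which are well approximated by linear sets. We
then show that tame rules generate tame reachability sets. The central step is a
dichotomy for a linear set of targets. Either the runs reaching it are confined to
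systems of smaller rank, or they can be pumped freely enough to fill it
asymptotically.

\subsection{Tame sets}

A \emph{linear set} is $L=b+P\subseteq\N^m$, where the monoid $P$ is generated by
finitely many \emph{periods}. The norm of a vector is the largest absolute value of
its entries, and the \emph{size} of $L$ is the largest norm of $b$ and the periods.
We write $\Z P$ and $\cone P$ for the group and the rational cone generated by $P$.
The dimension of $L$, and of $P$, is that of $\cone P$. The set $\supp P$ consists
of the coordinates on which some period is positive. A \emph{direction} of $P$ is
an integer vector in the relative interior of $\cone P$. Equivalently, it is an
integer vector that is a positive rational combination of all the periods.

A set $X$ is \emph{$(\varphi,n)$-dense} in $L$ if the following holds. For all
$n'\ge n$, all $x\in b+\Z P$ and all directions $p$, both of norm at most $n'$,
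there is $1\le k_0\le\varphi(n')$ such that
\[
x+kp\in X\quad\text{for every positive multiple $k$ of $k_0$.}
\]
The set $X$ is \emph{$(\varphi,s)$-tame} if, for every $n\ge s$ and every linear
set $\Phi$ of size at most $n$, the set $X\cap\Phi$ is covered by linear subsets of
$\Phi$ of size at most $\varphi(n)$ in which $X$ is $(\varphi,n)$-dense.

\paragraph{Conventions on bounds.}
Fix $D\ge1$. All sets below have dimension $O(D)$, and all thresholds $s$ are at
least $cD$ for a sufficiently large absolute constant $c$. Suppose that the given
sets are $(\psi,s)$-tame. An object is \emph{bounded} if its size is at most
$(\J_1^{\,m}\psi)(n)$, where $m=O(D)$ and $n\ge s$ bounds the sizes of the objects
it depends on. The size of a run or a walk includes all vectors in it, and that of
a rational includes its denominator. The words \emph{dense} and \emph{tame},
without parameters, refer to such bounds.

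Each of the following operations increases $m$ by at most an absolute constant.
\begin{enumerate}
\item[(B1)] Composing bounds, or iterating a bound a bounded number of times.
\item[(B2)] Boolean operations and projections on semilinear sets, decomposition
into linear sets with linearly independent periods, solving linear systems over
$\Z$ or $\mathbb Q$, and converting between generators and inequalities of cones.
All of these have elementary bounds~\cite{CH16,Schr86}.
\item[(B3)] Applying Dickson's lemma. A sequence in $\{1,\dots,l\}\times\N^a$ is
\emph{bad} if no term is greater than or equal to an earlier term with the same
first component. If the $i$th term has norm less than $g^i(n)$, a bad sequence has
length at most $(\J_0^{\,a}h)^l(an)$, where $h=a\cdot g$~\cite{FFSS11,SS13}. We
always have $a=O(D)$, so~\eqref{eq-J} applies.
\end{enumerate}
Apart from the calls to the induction hypothesis in Lemma~\ref{lem-slice}, which we
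count separately, the proofs nest only a constant number of these operations. The
one exception is Lemma~\ref{lem-dich}, which does so at each of at most $D+1$ levels
of an induction. By~\eqref{eq-J}, all resulting bounds are at most $\J_2\psi$.

\begin{lemma}\label{lem-closure}
Semilinear sets of bounded size are tame. Tame sets are closed under union, binary
intersection, projection and product with $\N^m$. The covers of a tame set $X$ can
be chosen with their bases in $X$. In particular a nonempty tame set has a bounded
element.
\end{lemma}
\begin{proof}
We use two observations. First, density in $L$ implies density in any linear subset
of $L$ of the same dimension. Second, we may leave in a cover arbitrary bounded
linear subsets of $\Phi$ of smaller dimension, and treat them recursively.

A linear set is dense in itself, which settles semilinear sets. Unions are
immediate. For $X\cap X'$, cover $X\cap\Phi$ by sets $L$ and each $X'\cap L$ by sets
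$L'$. Either both $X$ and $X'$ are dense in $L'$, or $\dim L'<\dim\Phi$.

Let $\pi$ be a projection. For $\pi(X)$, cover $X\cap\pi^{-1}(\Phi)$ and project.
Density is preserved, because a bounded multiple of each direction of $\pi(P)$ is
the image of a bounded direction of $P$. For $\pi^{-1}(X)$, cover $X\cap\pi(\Phi)$
by sets $L$ and decompose $\Phi\cap\pi^{-1}(L)$ into linear sets $L'$. If
$\dim L'=\dim\Phi$, then $\pi(L')\subseteq L\subseteq\pi(\Phi)$ have equal
dimensions. So $X$ is dense in $\pi(L')$, and $\pi^{-1}(X)$ is dense in $L'$.

Finally let $X$ be dense in $L=b+P$. By the two observations we may assume that the
periods are independent. Density gives a bounded $x\in X\cap L$. Replace $L$ by
$x+P$ and $L\setminus(x+P)$. The latter is a union of bounded linear sets of
smaller dimension.
\end{proof}

\subsection{Monotone systems}

A \emph{monotone system} of dimension $d$ has finitely many states and rules. A rule
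$\tau$ has a parent state, $a\le2$ child states, and a set
$X_\tau\subseteq(\N^d)^{a+1}$ of \emph{instances}. For an instance
$\iota=(y_1,\dots,y_a,z)$ we write $y_j(\iota)=y_j$ and $e(\iota)=z-\sum_jy_j$.

A \emph{run} is a finite tree whose nodes carry a state and a vector of $\N^d$. At
each node, some rule $\tau$ fits the states, and for some $\iota\in X_\tau$ the
vectors $c_j$ of the children and the vector $c$ of the node satisfy
\[
c_j\ge y_j(\iota),\qquad c=e(\iota)+\textstyle\sum_jc_j .
\]
Rules of arity $0$ are \emph{leaf rules}. Let $R_q$ be the set of root vectors of
runs with root state $q$. The \emph{rank} of the system is $d$ plus the largest
affine dimension of a set $R_q$, where the empty set counts as $0$.

\begin{proposition}\label{prop-tame}
Consider a monotone system of dimension at most $D$ and rank at most $r$, with at
most $s$ states and $s$ rules, and with $(\varphi,s)$-tame instance sets. Then every
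$R_q$ is $(\J_{4r+2}\varphi,s)$-tame.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-upper}]
An EBVASS is a monotone system with linear instance sets: each constraint
contributes two periods to each up-transition. Add a coordinate that counts
transitions. The rank is then at most $2D+2$, and the instance sets are
$(\J_2\sigma,s)$-tame for some $s=O(n)$. By Proposition~\ref{prop-tame},
Lemma~\ref{lem-closure} and~\eqref{eq-J}, the set $R_q\cap(\{0\}^D\times\N)$ is empty
or has an element of norm at most $\J_{O(D)}\sigma(s)$.
\end{proof}

The rest of the section proves Proposition~\ref{prop-tame} by induction on $r$. For
$r=0$ the dimension is $0$ and the claim is trivial. Let $r>0$. Put $\kappa=4r-2$,
so that systems of smaller rank cost one application of $\J_\kappa$, and take
$\psi=\J_{\kappa+1}\varphi$ in the conventions on bounds.

A child that ranges over a known tame set $Y$ can be \emph{absorbed} into its rule.
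For a second child, replace each instance $(y_1,y_2,z)$ by all the pairs
$(y_1,\,z+c-y_2)$ with $c\in Y$ and $c\ge y_2$. Other positions are treated alike.
The new instance set is tame by Lemma~\ref{lem-closure}.

\paragraph{Two ways of lowering the rank.}
Let $O_q\subseteq\N^d$, for each state $q$, be a nonempty upward closed set whose
minimal elements have norm at most $N$. An \emph{abstraction} is a vector
$\ab\in(\{0,\dots,N-1\}\cup\{\omega\})^d$, and $\Omega(\ab)$ is its set of
$\omega$-coordinates. A vector \emph{matches} $\ab$ if they agree outside
$\Omega(\ab)$. The abstraction \emph{avoids} $O_q$ if no vector matching it lies in
$O_q$. Let $c^I$ be $c$ with $\omega$ placed on the coordinates in $I$ and on all
entries at least $N$. Writing $\mathbf 1_I$ for the characteristic vector of $I$,
we have
\begin{equation}\label{eq-avoid}
c^I\text{ avoids }O_q\iff c+N\mathbf 1_I\notin O_q .
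\end{equation}
An \emph{annotation} of a run gives each node an abstraction that is matched by its
vector and avoids the set $O_q$ of its state. It is \emph{upward} if $\Omega$ can
only grow from child to parent, and \emph{downward} if $\Omega$ can only grow from
parent to child.

\begin{lemma}\label{lem-slice}
In a system of rank at most $r$, the following subsets of $R_q$ are tame.
\begin{enumerate}
\item[(a)] The set $Y^\uparrow_{q,\ab}$ of roots of runs having an upward annotation
with $\ab$ at the root, and the analogous set $Y^\downarrow_{q,\ab}$.
\item[(b)] The set of roots of runs all of whose vectors satisfy $|f|\le A$, where
$f$ is an integer linear form that is non-constant on every $R_{q'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (b), store the value of $f$ in the state, and keep the instances $\iota$ for
which $f(e(\iota))$ is consistent with the stored values. All affine dimensions
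decrease, so the rank decreases.

For (a), treat the possible sets $I=\Omega(\ab)$ by increasing cardinality in the
upward case, and by decreasing cardinality in the downward case. For a given $I$,
take as states the pairs $(q,\ab)$ such that $\ab$ avoids $O_q$ and $\Omega(\ab)=I$.
Children with another $\Omega$ have already been treated, and we absorb them. The
coordinates outside $I$ are known from the states. Keep the instances consistent
with them, and project onto $I$. Since $O_q\neq\emptyset$, we have $|I|<d$, so the
rank decreases.

In both cases we nest $O(D)$ applications of Lemma~\ref{lem-closure} and of the
induction hypothesis, each costing at most $\J_\kappa$. By~\eqref{eq-J} the sets are
$(\psi,s')$-tame, where $s'$ is elementary in the size of the system and in $N$, $A$
and $f$.
\end{proof}

\paragraph{Reduction to strongly connected systems.}
A rule is \emph{useful} if it occurs in some run. The graph of a system has an edge
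from each child state of a rule to its parent state. A system is \emph{thin} if it
has no binary rule, and \emph{branching} otherwise.

\begin{lemma}\label{lem-scc}
Consider a strongly connected system of rank at most $r$ whose rules are all
useful. If it is thin, every $R_q$ is tame. If it is branching, every $R_q$ has a
tame subset containing the roots of all its runs that have a binary node.
\end{lemma}

This lemma implies Proposition~\ref{prop-tame}. Delete the useless rules, and treat
the at most $s$ strongly connected components in order, absorbing children from
earlier components. One absorption followed by Lemma~\ref{lem-scc} costs at most
$\J_{\kappa+1}^3$. An arbitrary thin system thus costs at most
$\J_{\kappa+1}^{3s}\le\J_{\kappa+2}^3$. In a branching component, the runs without
binary nodes are those of a thin system, so the component costs at most
$\J_{\kappa+2}^4$. The total is at most
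$\J_{\kappa+2}^{4s}\le\J_{\kappa+3}^4\le\J_{\kappa+4}=\J_{4r+2}$.

\subsection{Strongly connected systems}

We now prove Lemma~\ref{lem-scc}.

\paragraph{Normal form.}
Split each rule along a cover of its instance set, as in Lemma~\ref{lem-closure},
and delete the useless pieces. Each rule $\tau$ now comes with a bounded linear set
$L_\tau=\iota_\tau+P_\tau$ such that $\iota_\tau\in X_\tau\subseteq L_\tau$ and
$X_\tau$ is dense in $L_\tau$. The graph is unchanged.

In the thin case a run has a single leaf. We treat the leaf rules one at a time, so
we may assume that there is only one. We denote its state by $q_0$ and its monoid
of periods by $P_0$. In the branching case we delete the leaf rules that occur in no
run with a binary node, and we put $P_0=\{0\}$. In both cases all other rules are
kept. From now on $R_q$ refers to the resulting system.

\paragraph{Steps and cycles.}
A \emph{step} from $q'$ to $q$ consists of a rule with parent state $q$, an instance
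$\iota$, and a child position $j$ with state $q'$. If the rule is binary, the step
also has a \emph{side}: a vector $c\ge y_{3-j}(\iota)$ that is reachable at the state
of the other child. The \emph{effect} of the step is $e(\iota)$, plus $c$ if there is
a side. It can be applied to any vector greater than or equal to $y_j(\iota)$.

A \emph{walk} is a sequence of consecutive steps. A \emph{cycle} is a closed walk,
and it is \emph{simple} if it repeats no state before closing. Applying a walk to a
reachable vector gives a reachable vector. Every edge of a run is a step.

\begin{lemma}\label{lem-cover}
Consider a run with root vector $v$, and let $t\le v$. There is a run, bounded in
terms of $t$ and using only rules of the given run, that has the same root state and
a root vector $v'\ge t$. Moreover $v-v'$ is a sum of vectors $e(\pi)$ with
$\pi\in\cone P_\tau\cap\Z P_\tau$, and of effects of cycles whose sides are roots of
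proper subruns of the given run.
\end{lemma}
\begin{proof}
Move from the root to a lowest node with the same state and a vector at least $t$.
The path skipped is a cycle. Let this node use $\iota=(y_1,\dots,y_a,z)\in X_\tau$
and have children $c_j$. Cover the instances of $\tau$ whose last component is at
least $\min(t,z)$ by linear subsets of $L_\tau$ with bases among these instances.
Let $\iota'$ be the base of a set containing $\iota$. Then $\iota'$ is bounded,
$\iota'\le\iota$, and $\iota-\iota'\in\cone P_\tau\cap\Z P_\tau$.

Continue recursively in child $j$ with the target
\[
t_j=y_j(\iota')+\min(t,\,c_j-y_j)\le c_j ,
\]
and combine the results using $\iota'$. The new root is at least
$\min(t,z)+\sum_j\min(t,c_j-y_j)\ge t$, and $v-v'$ has the stated form.

Because we always move to a lowest node, the pairs of a state and a target along a
branch of the recursion form a bad sequence. Each target is bounded in terms of the
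previous one, so (B3) bounds the depth.
\end{proof}

Let $N_0$ bound the norm of $v'$ for the targets $0$ and $y_j(\iota_\tau)$. A step is
\emph{basic} if its instance is $\iota_\tau$ and its side, if any, has norm at most
$N_0$. Every edge of the graph carries a basic step. Let $\Gamma$ be the finite
family consisting of the effects of simple cycles of basic steps and the vectors
$e(\pi)$ for all periods $\pi$ of all rules. Let $K$, $G$ and $U$ be the cone, the
group and the vector space generated by $\Gamma$, and let $M=K\cap G$.

\emph{The effect of every cycle lies in $M$.} To see this, use induction on the size
of the largest run needed for a side. Replace each instance by $\iota_\tau$, and
replace each side using Lemma~\ref{lem-cover}. This subtracts an element of $M$ and
leaves a cycle of basic steps, which decomposes into simple ones. Applying the lemma
with $t=0$ now gives
\begin{equation}\label{eq-over}
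R_q\subseteq B_q+M,
\end{equation}
where $B_q$ is the set of elements of $R_q$ of norm at most $N_0$.

\paragraph{Deep vectors.}
A vector is \emph{$T$-deep} if all its entries are at least $T$.

\begin{lemma}\label{lem-deep}
Either all sets $R_q$ are tame, or for every $T$ each $R_q$ contains a $T$-deep vector
bounded in terms of $T$. In the latter case, if the system is branching, some bounded
cycle has an effect that is positive in every coordinate.
\end{lemma}
\begin{proof}
Let $T_0$ be a bounded threshold, to be chosen in Case 2.

\smallskip\noindent{\bf Case 1:} no reachable vector is $T_0$-deep. We maintain upward
closed sets $O_q$ disjoint from $R_q$, starting with the $T_0$-deep vectors. Label
each run from the leaves upwards, giving a node with vector $c$ the abstraction
$c^I$, where $I$ is the union of the sets $\Omega$ of its children. If this always
yields an annotation, then $R_q=\bigcup_\ab Y^\uparrow_{q,\ab}$ is tame.

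Otherwise take a lowest node where avoidance fails, with state $q$ and rule $\tau$.
By~\eqref{eq-avoid} it is not a leaf. Let its children have states $q_j$ and
abstractions $\ab_j$. Consider the tame set of tuples $(\iota,(c_j)_j)$ such that
\[
\iota\in X_\tau,\quad c_j\ge y_j(\iota),\quad c_j\text{ matches }\ab_j,\quad
e(\iota)+\textstyle\sum_jc_j\in O_q .
\]
It is nonempty: add $N$ to the $\omega$-coordinates of the children and
use~\eqref{eq-avoid}. Take a bounded tuple. Since $R_q\cap O_q=\emptyset$, some $c_j$
lies below no element of $R_{q_j}$. Add its upward closure to $O_{q_j}$ and repeat.
As $c_j$ matches $\ab_j$, it was not in $O_{q_j}$. The added vectors thus form a bad
sequence, and by (B3) the process stops with bounded sets $O_q$.

\smallskip\noindent{\bf Case 2:} some reachable vector is $T_0$-deep. By
Lemma~\ref{lem-cover} and by following basic steps, every $R_q$ contains a bounded
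$T_1$-deep vector. Here $T_1$ can be any prescribed bounded number, for a suitable
$T_0$.

In the branching case, take a cycle of basic steps through a binary rule and replace
one side by a $T_1$-deep vector. For $T_1$ large enough, the cycle has a positive
effect and is applicable to $T_1$-deep vectors. Iterating it gives arbitrarily deep
vectors.

In the thin case, let $T_1$ exceed the norm of the base of the leaf rule. A bounded
run to a $T_1$-deep vector at $q_0$ consists of a leaf $z$ followed by a cycle whose
effect is positive outside $\supp P_0$. By density we can start instead from
$z+k\pi$, with $\pi$ a direction of $P_0$ and $k$ large, and iterate this cycle $T$
times.

In both cases, basic steps carry the deep vectors to all states.
\end{proof}

We assume the second alternative from now on.

\paragraph{Carriers and cosets.}
Fix a state $q$. Every rule $\tau$, except the leaf rule of the thin case, has a
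\emph{carrier}: a bounded cycle at $q$ with a marked occurrence of $\tau$. For a unary
or binary rule the occurrence is a basic step. A leaf rule of the branching case
starts a run without binary nodes that can serve as a side. By Lemma~\ref{lem-cover}
it starts a bounded such run, and we use that run as a side of the carrier. We may
increase the marked instance within $X_\tau$, provided that for binary $\tau$ we also
supply a large enough side.

\begin{lemma}\label{lem-coset}\leavevmode
\begin{enumerate}
\item[(a)] For each $q$, the group $G$ is generated by $P_0$ and the effects of bounded
cycles at $q$.
\item[(b)] A linear form that is nonzero on $U$ is non-constant on every $R_q$.
\item[(c)] There are cosets $C_q$ of $G$ such that every step from $q'$ to $q$
translates $C_{q'}$ to $C_q$. In the thin case $R_q\subseteq C_q$. In the branching
case, every side and every root of a run with a binary node lies in the coset of its
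state.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The effect of a simple cycle is the difference of the effects of two cycles at
$q$. Let $\pi$ be a period of a rule $\tau$ with marked instance $\iota$, and let
$\pi^\circ$ be a direction of $P_\tau$. For some bounded $k$, both $\iota+k\pi^\circ$
and $\iota+\pi+k\pi^\circ$ lie in $X_\tau$. Put each of them in the carrier, with the
same deep side if $\tau$ is binary. The two effects differ by $e(\pi)$.

(b) Each generator in (a) is a difference of two elements of $R_q$. For a cycle, apply
it to a deep vector. For a period of $P_0$, vary the leaf of a run as in (a).

(c) In the thin case, the leaves of two runs to $q$ are congruent modulo $G$, and
their walks become cycles when followed by one walk back to $q_0$. So $R_q$ lies in a
single coset.

In the branching case, two sides for the same position of the same rule are
congruent, since either can be used in the same cycle. Every state has a walk to the
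state of such a position. Hence all sufficiently deep elements of $R_q$ are congruent,
and we let $C_q$ be their coset. Deep reachable vectors can serve as sides, so all
sides lie in their cosets.

In both cases, applying a step to a very deep reachable vector shows that it respects
the cosets. Finally, the root of a run with a binary node is obtained from a side by
a walk.
\end{proof}

It remains to show that $R_q\cap C_q$ is tame. By~\eqref{eq-over} this set is contained
in the bounded semilinear set
\[
S_q=\N^d\cap C_q\cap(B_q+M).
\]

\paragraph{Limits of cycles.}
A period of a binary rule can only be used together with a side that supplies what
it consumes. Accordingly, let $K_\infty\subseteq K$ be the cone generated by
\begin{itemize}
\item the vectors $e(\pi)$, for the periods $\pi$ of leaf rules and unary rules;
\item the vectors $e(\pi)+w$, where $\tau$ is binary, $\pi\in\cone P_\tau$, $w\in K$,
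and $w\ge y_j(\pi)$ for some $j\in\{1,2\}$.
\end{itemize}
By (B2), finitely many bounded vectors of these two kinds generate $K_\infty$. In the
branching case, taking $\pi=0$ shows that $K_\infty$ contains all nonnegative vectors
of $K$.

Call a vector $g$ \emph{approximable} if, for every state $q$ and every
$\varepsilon>0$, there is a cycle at $q$, bounded in terms of $g$ and $1/\varepsilon$,
such that a positive multiple of its effect is within $\varepsilon$ of $g$.

\begin{lemma}\label{lem-approx}
Effects of bounded cycles are approximable. So are the generators of $K_\infty$,
except possibly the periods of $P_0$.
\end{lemma}
\begin{proof}
For a cycle, repeat it many times and connect it to $q$. For a generator $e(\pi)$ of
the first kind, choose a direction $\pi'$ almost proportional to $\pi$, and increase
the marked instance of the carrier by a large multiple of $\pi'$.

Consider a generator $e(\pi)+w$ of the second kind. Add to $\pi$ a small multiple of a
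direction of $P_\tau$. Add to $w$ small multiples of the sum of $\Gamma$ and of the
positive effect from Lemma~\ref{lem-deep}. After scaling, we may thus assume that
$\pi$ is a direction, that $w>y_j(\pi)$ in every coordinate, and that
$w=\sum_{\gamma\in\Gamma}n_\gamma\gamma$ with positive integers $n_\gamma$. We will
construct vectors $u_i\in R_q$ and numbers $k_i\to\infty$ such that $u_i/k_i\to w$ and
$\iota_\tau+k_i\pi\in X_\tau$. For large $i$, the image of $u_i$ under a fixed walk is
then a side for this instance. The resulting cycles approximate $e(\pi)+w$.

For each rule $\rho$, let $\pi_\rho$ be the combination of its periods with the
coefficients $n_\gamma$. It is a direction. By density, choose a bounded $m_0$ such
that, for all positive multiples $m$ of $m_0$, we have $\iota_\tau+m\pi\in X_\tau$ and
the marked instance of each $\rho$ can be increased by $m\pi_\rho$. For such an $m$ and
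for $u\in R_q$, build a cycle $W(u,m)$ at $q$ from the following pieces, joined by
fixed walks:
\begin{itemize}
\item each simple cycle $\gamma$ of $\Gamma$, repeated $mn_\gamma$ times;
\item the carrier of each rule $\rho$, with its marked instance increased by
$m\pi_\rho$. If $\rho$ is binary, the side of the marked step is the image of $u$ under
a fixed walk.
\end{itemize}
Let $a-1\ge1$ be the number of binary rules. The effect of $W(u,m)$ is $(a-1)u+mw+\nu$,
where $\nu$ depends on neither $u$ nor $m$. By inserting copies of the positive cycle
we make $\nu\ge0$. The total consumption of the cycle is linear in $m$. So there is a
bounded $\theta$, independent of $m$, such that $W(u,m)$ is well defined and
applicable to $u$ whenever $u$ is $\theta m$-deep.

Start from a bounded $\theta m_0$-deep $u_0\in R_q$, and apply $W(u_i,a^im_0)$ to $u_i$:
\[
u_{i+1}=au_i+a^im_0w+\nu .
\]
By induction $u_i$ is $\theta a^im_0$-deep, so the construction can continue. With
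$k_i=ia^{i-1}m_0$ we have
\[
u_i=k_iw+a^iu_0+\tfrac{a^i-1}{a-1}\,\nu .
\]
Hence the norm of $u_i/k_i-w$ is at most a bounded number divided by $i$.
\end{proof}

\subsection{Case analysis for a linear set of targets}

A linear set $b+P\subseteq\N^d$ is \emph{admissible} at $q$ if $b\in C_q$ and
$P\subseteq M$. Every linear subset of $S_q$ is admissible. Indeed its periods lie in
$G$ because $S_q\subseteq C_q$, and in $K$ because $S_q$ is contained in finitely many
translates of the closed cone $K$.

\begin{lemma}\label{lem-dich}
If $\Phi=b+P$ is admissible at $q$, then $R_q\cap\Phi$ is tame or $R_q$ is dense in
$\Phi$.
\end{lemma}

Given any linear set, decompose its intersection with $S_q$ into linear sets and apply
Lemma~\ref{lem-dich} to each. This shows that $R_q\cap C_q$ is tame, and so completes
the proof of Lemma~\ref{lem-scc}.

\begin{proof}[Proof of Lemma~\ref{lem-dich}]
We use downward induction on $\dim P$, for all states at once. There are three stages.
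The first collects enough cycles, the second uses them to reach deep targets, and the
third descends from deep targets to $\Phi$.

\paragraph{Stage 1: collecting cycles.}
Let $E$ be a finite set of steps containing the basic ones. Let $K_E\subseteq K$ be
the cone generated by $K_\infty$ and the effects of simple cycles over $E$. It contains
$P$: in the thin case $K_E=K$, and in the branching case $P\subseteq K_\infty$. We show
that $R_q\cap\Phi$ is tame or that, for some bounded $E$,
\begin{equation}\label{eq-full}
K_E-\cone P=U .
\end{equation}

Start with the basic steps, and suppose that~\eqref{eq-full} fails. Then some bounded
integer linear form $f$ is nonnegative on $K_E$, zero on $P$ and nonzero on $U$. No
cycle over $E$ has negative $f$-value. Shortest paths therefore give bounded integers
$h_{q'}$ such that every step of $E$, from $q'$ to $q''$ and with effect $\delta$,
satisfies
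\[
f(\delta)\ge h_{q''}-h_{q'} .
\]
Call an arbitrary step \emph{descending} if it violates this inequality. Unary steps
are never descending, because their base instance is in $E$ and $f$ is nonnegative on
the effects of their periods.

In a run without descending steps, the value of $f-h$ does not decrease from child to
parent. At a leaf with rule $\tau$, the value of $f$ is at least $f(\iota_\tau)$. So
$|f|$ is bounded throughout the run in terms of its value at the root.
Lemmas~\ref{lem-coset}(b) and~\ref{lem-slice}(b) give the following.
\begin{quote}
$(\ast)$ For each state $q'$ and each integer $A$, some tame subset of $R_{q'}$ contains
all roots with $f=A$ of runs without descending steps.
\end{quote}
The form $f$ is constant on $\Phi$. Hence, if no step is descending, $R_q\cap\Phi$ is
tame and we are done.

Otherwise we find a \emph{bounded} descending step. Choose a descending step whose side
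has a run of least size. That run has no descending step. Let $\tau$ be the rule of the
chosen step, and let $j$ and $q'$ be the position and the state of its side. Put
\[
\Sigma=\{(\iota,c)\in L_\tau\times S_{q'} : c\ge y_j(\iota)\}.
\]
Let $V$ be the set of $(\iota,c)\in\Sigma$ such that $\iota\in X_\tau$ and
$\delta=e(\iota)+c$ violates the inequality above. This set is tame, and we need a
bounded element of it with $c\in R_{q'}$. Cover $V$ by bounded linear subsets of
$\Sigma$ in which it is dense, and let $\Lambda$ be one that contains the chosen step.
The projection of $\Lambda$ on $c$ is an admissible set $b'+P'$.

\smallskip\noindent{\bf Case 1:} $f$ vanishes on $P'$. The chosen side has $f$-value
$f(b')$. By $(\ast)$ it lies in a tame set $Y\subseteq R_{q'}$. So
$\{(\iota,c)\in V:c\in Y\}$ is tame and nonempty, and it has a bounded element.

\smallskip\noindent{\bf Case 2:} $f$ does not vanish on $P'$. Then
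$\dim(P'+P)>\dim P$, and the induction hypothesis applies to $\Phi'=b'+P'+P$. If
$R_{q'}\cap\Phi'$ is tame, use it as $Y$ in Case 1.

Otherwise $R_{q'}$ is dense in $\Phi'$. Let $(\iota,b')$ be the base of $\Lambda$, let
$(\pi,p')$ be the sum of its periods, and let $p$ be the sum of the periods of $P$. Then
$p'+p$ is a direction of $P'+P$. For some bounded $k$ we thus have both
\[
(\iota+k\pi,\ b'+kp')\in V\qquad\text{and}\qquad b'+kp'+kp\in R_{q'} .
\]
Since $p\ge0$ and $f(p)=0$, the instance $\iota+k\pi$ with the side $b'+kp'+kp$ is a
bounded descending step.

\smallskip
Add the new step to $E$ and repeat, with a new $f$. To bound the process, decompose once
and for all each set $\Sigma$ into bounded linear sets with independent periods. Each
of these is a copy of some $\N^a$ with $a\le4d$. Its periods $(\pi,w)$ satisfy
$\pi\in\cone P_\tau$, $w\in K$ and $w\ge y_j(\pi)$, so $e(\pi)+w\in K_\infty$. A step
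lying above a step of $E$ in the same copy is therefore not descending. Hence the added
steps form a bad sequence, and (B3) applies.

From now on we assume~\eqref{eq-full}.

\paragraph{Stage 2: reaching deep targets.}
We prove the following.
\begin{quote}
$(\ast\ast)$ For each direction $p$ of $P$ there is a bounded $T(p)$ with this property.
If $x\in C_q$ is at least $T(p)$ outside $\supp P$, then $x+kp\in R_q$ for all positive
multiples $k$ of a number bounded in terms of $x$ and $p$.
\end{quote}

The vector $p$ lies in the interior of $K_E$ relative to $U$. Otherwise some form that
is nonzero on $U$ would be nonnegative on $K_E$ and zero at $p$. It would then vanish on
$P$, contradicting~\eqref{eq-full}.

Using Lemma~\ref{lem-approx}, approximate the generators of $K_E$ other than the periods
of $P_0$, closely enough for $p$ to remain in the interior. A bounded precision suffices
by (B2). Add the cycles of Lemma~\ref{lem-coset}(a). We obtain bounded cycles at $q$,
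with effects $\delta_1,\dots,\delta_l$, that together with $P_0$ generate $G$, and such
that
\[
p=p_0+\textstyle\sum_i\lambda_i\delta_i .
\]
Here the $\lambda_i$ are positive rationals, $p_0$ is in the relative interior of
$\cone P_0$, and all of them are bounded. Let $T'$ be such that these cycles are
applicable to all $T'$-deep vectors, and put $T(p)=T'+\sum_i\|\delta_i\|$.

Take a $T(p)$-deep $u\in R_q\cap C_q$ with a bounded run. Write
$x-u=g+\sum_i\eta_i\delta_i$ with bounded $g\in\Z P_0$ and $\eta_i\in\Z$. For all
positive multiples $k$ of a suitable bounded number, the following hold.
\begin{itemize}
\item The vector $u'=u+g+kp_0$ lies in $R_q$, and $u'\ge u$. In the thin case we add
$g+kp_0$ to the leaf, using density. In the branching case $u'=u$.
\item The numbers $m_i=k\lambda_i+\eta_i$ lie in $\N$.
\item The vector $x+kp=u'+\sum_im_i\delta_i$ is $T(p)$-deep.
\end{itemize}
Let $m=\max_im_i$. Starting from $u'$, proceed in phases $t=1,\dots,m$, and apply cycle
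$i$ in phase $t$ if $\lfloor tm_i/m\rfloor>\lfloor(t-1)m_i/m\rfloor$. Between cycles, the
current vector is within $\sum_i\|\delta_i\|$ of the segment from $u'$ to $x+kp$. It is
therefore $T'$-deep, and the next cycle is applicable. We end at $x+kp$, which proves
$(\ast\ast)$.

\paragraph{Stage 3: descending to $\Phi$.}
Let $p^\circ$ be the sum of the periods of $P$, and let $T=\max(T(p^\circ),\|b\|+1)$. Call
$c\in\N^d$ \emph{open} at $q'$ if some walk leads from a $T$-deep vector at $q$ to a vector
of $c+P$ at $q'$. The starting vector need not be reachable. The open vectors form an
upward closed set.

We maintain nonempty upward closed sets $O_{q'}$ whose minimal elements are open, with
bounded witnesses. Walks of basic steps provide the initial sets. We have:
\begin{quote}
$(\diamond)$ If $c\in O_{q'}\cap C_{q'}$, then $R_{q'}$ contains an element of $c+P$ that
is bounded in terms of $c$.
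\end{quote}
Indeed the witnessing walk starts from some $v\in C_q$, by Lemma~\ref{lem-coset}(c). By
$(\ast\ast)$, $v+kp^\circ\in R_q$ for a bounded $k$, and we apply the walk to this vector.

Call the family $(O_{q'})$ \emph{stable} if, whenever $\ab$ avoids $O_{q'}$, every
$c\in R_{q'}$ matching $\ab$ lies in $Y^\downarrow_{q',\ab}$. Suppose that it is not
stable, and take a counterexample $(q',\ab,c)$ with a run of least size. Its root is not a
leaf. Let $\tau$ be the rule at the root, let the children have states $q_j$ and vectors
$c_j$, and let $I=\Omega(\ab)$.

If every $c_j^I$ avoided $O_{q_j}$, minimality would give downward annotations of the
children, and hence $c\in Y^\downarrow_{q',\ab}$. By~\eqref{eq-avoid} we may therefore
assume that $c_1+N\mathbf 1_I\in O_{q_1}$. If there is a second child, it lies in the tame
set
\[
Z=(O_{q_2}\cap C_{q_2})\ \cup\ \textstyle\bigcup_{\ab'}Y^\downarrow_{q_2,\ab'} .
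\]
Indeed $c_2\in C_{q_2}$ because it is a side, and if $c_2\notin O_{q_2}$ then minimality
applies to the abstraction $c_2^\emptyset$.

Consider the tuples $(\iota,c_1',c_2')$ such that
\[
\iota\in X_\tau,\quad c_j'\ge y_j(\iota),\quad c_1'\in O_{q_1},\quad c_2'\in Z,\quad
c':=e(\iota)+c_1'+c_2'\text{ matches }\ab ,
\]
omitting $c_2'$ if $\tau$ is unary. They form a tame set, which is nonempty because we can
take $c_1'=c_1+N\mathbf 1_I$ and $c_2'=c_2$. Take a bounded tuple. Some bounded element of
$c_2'+P$ is reachable, either by $(\diamond)$ or because $c_2'$ itself is. Use it as the
side of a step with instance $\iota$, and append this step to the witness for $c_1'$. This
is a bounded witness that $c'$ is open. As $c'$ matches $\ab$, it is not in $O_{q'}$. Add
its upward closure and repeat. The added vectors form a bad sequence, so by (B3) we reach
a bounded stable family.

Every element of $\Phi$ matches $\ab=b^{\supp P}$. There are two cases.

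\smallskip\noindent{\bf Case 1:} $\ab$ avoids $O_q$. By stability,
$R_q\cap\Phi=Y^\downarrow_{q,\ab}\cap\Phi$, which is tame.

\smallskip\noindent{\bf Case 2:} $\ab$ does not avoid $O_q$. By~\eqref{eq-avoid},
$b+Np^\circ\in O_q$. So a bounded cycle at $q$ leads from a $T$-deep vector $v$ to a vector
of $\Phi$. Outside $\supp P$, its effect $\delta$ equals $b-v$ and is negative.

Let $x\in b+\Z P$ and let $p$ be a direction of $P$. The vector $x-T(p)\delta$ satisfies
the hypothesis of $(\ast\ast)$. Hence $x+kp-T(p)\delta\in R_q$ for all positive multiples
$k$ of a bounded number. For $1\le i\le T(p)$ we have $x+kp-i\delta\ge v$. This holds
outside $\supp P$ because $x$ agrees with $b$ there, and on $\supp P$ once $k$ exceeds a
bounded number. We can thus apply the cycle $T(p)$ times, which gives $x+kp\in R_q$.
Therefore $R_q$ is dense in $\Phi$.
\end{proof}

\section{Conclusion}

Satisfiability of \fotwo on data trees, emptiness of \dad and reachability in EBVASS are
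\hack-complete. The passage from words to trees thus raises the complexity of the logic
from $\mathbf F_\omega$ to $\mathbf F_{\omega^\omega}$.

The two bounds hold for a range of models. The lower bound needs only constraints of the
form $\mathsf C_b\ominus\mathsf C_b\to\mathsf C_b$. The upper bound allows constraints that
depend on the transition and that distinguish the left child from the right one. It
therefore also covers the non-commutative EBVASS considered at the end of~\cite{JSD16}.
The lower bound depends on merging, and says nothing about BVASS.

For a fixed, sufficiently large number $D$ of counters, Remark~\ref{rem-fixed} and
Theorem~\ref{thm-upper} place EBVASS reachability at level $\omega^{\Theta(D)}$ of the
fast-growing hierarchy. We have not determined the exact level.

\end{document}
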